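# Sharp dimension and trace theorems for PDE-constrained measures, and the Federer–Vol'pert theorem in BD

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the least Hausdorff dimension of a measure satisfying a constant-coefficient linear PDE. This proves the dimension conjecture of Raiţă and of Arroyo-Rabasa, De Philippis, Hirsch and Rindler. We also prove the corresponding trace inequalities for Riesz potentials, in a range that is optimal for constant-rank constraints. At the codimension-one endpoint, we prove the Meyers–Ziemer inequality for every $\mathbb C$-elliptic operator. It follows that $\mathcal H^{n-1}$-almost every point is a Lebesgue point or a jump point of a given function of bounded deformation.

## 1. Results

Differential operators on $\mathbb R^n$, $n\ge2$, are homogeneous and have constant real matrix coefficients. For a positive measure $\mu$ put
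$$[\mu]_s=\sup_{x,r}r^{-s}\mu(B(x,r)).$$

By work of Bourgain–Brezis [BB], Van Schaftingen [VS] and Raiţă–Spector [RS], an elliptic system $Au=f$, $\mathcal Cf=0$ satisfies the Sobolev estimates with $L^1$ data exactly when the constraints on $f$ exclude Dirac masses. For the gradient much more is known: the sharp dimension of $Du$, trace inequalities on arbitrary sets, and the structure of the discontinuity set. The classical proofs use the coarea formula, which general operators lack. We extend all three results.

For an operator $\mathcal C$ of order $m\ge1$, define
$$d=\max\Big\{\dim H:\ H\subset\mathbb R^n\text{ a subspace},\ \bigcap_{\xi\in H}\ker\mathcal C(\xi)\ne\{0\}\Big\}.$$
Thus $\mathcal C$ is cocanceling exactly when $d<n$.

**Theorem 1.** *Let $f$ be a vector Radon measure on an open set. Suppose that $\mathcal Cf=\sum_{|\gamma|<m}\partial^\gamma g_\gamma$ for some Radon measures $g_\gamma$. Then $|f|\ll\mathcal H^s$ for every $0<s<n-d$.*

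This is sharp for every $\mathcal C$: if $\mathcal C(\xi)\theta=0$ on $H$, then $\theta\,\mathcal H^{n-d}|_{H^\perp}$ is $\mathcal C$-free. Theorem 1 proves Conjecture 1.6 of [ADHR], also posed in [R, Question 5.11].

The general bound previously known uses the $\ell$-wave cones of [ADHR]; see [St2, Ay] for extensions and for improvements in particular cases. That bound is sharp for first-order systems and scalar second-order operators, but not in general. For $\partial_1^3+\partial_2^3+\partial_3^3$ it gives dimension $1$, while Theorem 1 gives $2$.

**Theorem 2.** *Let $d<\alpha<n$. Let $T$ be a Fourier multiplier whose symbol is smooth off the origin and homogeneous of degree $-\alpha$, for example the Riesz potential $I_\alpha$. Then*
$$\int|Tf|\,d\mu\le C[\mu]_{n-\alpha}\|f\|_1\qquad\text{for all }f\in L^1\cap L^\infty\text{ with }\mathcal Cf=0.$$
*If $\mathcal C$ has constant rank, the inequality for $I_\alpha$ fails for every $\alpha\in(0,n)$ with $\alpha\le d$.*

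The inequality was known for divergence-free fields [RSS] and for gradients [SST]. Both papers ask whether it holds, in some range of $\alpha$, for general operators. The estimates of [GRV] concern $L^q(\mu)$ with $q>1$.

For the systems of [RS], with $A$ elliptic of order $k$, one can combine $\mathcal C$ with an annihilator of $A$ as in [RS, Lemma 2.2]. Theorem 2 then gives $\int|D^{k-j}u|\,d\mu\le C[\mu]_{n-j}\|f\|_1$, for $1\le j\le\min(k,n-1)$, whenever their condition (CC) holds on every $j$-dimensional subspace.

The next two theorems concern the endpoint. An operator $A$ is *$\mathbb C$-elliptic* if $A(\xi)$ is injective over $\mathbb C$ for every $\xi\in\mathbb C^n\setminus\{0\}$. Examples are the symmetric gradient and, for $n\ge3$, its trace-free part.

**Theorem 3.** *If $A$ is $\mathbb C$-elliptic of order $k$, then*
$$\int|D^{k-1}u|\,d\mu\le C[\mu]_{n-1}\|Au\|_1\qquad(u\in C_c^\infty).$$

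For $k=1$, $\mathbb C$-ellipticity is also necessary [GRV, Theorem 1.4], so this characterizes the first-order operators that satisfy the inequality. It was known for $A=D^k$ [MZ], and for surface measure on Lipschitz hypersurfaces (see [GRV, AS]). The general case was left open in [GRV], even for the symmetric gradient. By duality, Theorem 3 shows that every vector measure $\lambda$ with $[|\lambda|]_{n-1}<\infty$ is the divergence of a bounded *symmetric* matrix field.

Let $BV^A(\Omega)$ consist of the $u\in L^1(\Omega)$ for which $Au$ is a finite measure. Write $S_u$ for the set of non-Lebesgue points and $J_u$ for the set of approximate jump points, as in [AFP].

**Theorem 4.** *If $A$ is first-order and $\mathbb C$-elliptic, then $\mathcal H^{n-1}(S_u\setminus J_u)=0$ for every $u\in BV^A(\Omega)$. In particular, this holds for $u\in BD(\Omega)$.*

For $BV$ this is the Federer–Vol'pert theorem. For $BD$ it was a long-standing problem; see [AS, §2.4]. Kohn [K] proved a capacity estimate, which gives $\dim(S_u\setminus J_u)\le n-1$. Ambrosio, Coscia and Dal Maso [ACD] proved $|Eu|(S_u\setminus J_u)=0$. For general $A$, even $|Au|(S_u\setminus J_u)=0$ was a conjecture [AS]. It follows from Theorem 4, because $|Au|\ll\mathcal H^{n-1}$ [A].

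Two stronger statements are not proved here. One is the endpoint $|f|\ll\mathcal H^{n-d}$, which is also suggested in [ADHR]. The other is Theorem 3 for higher-order elliptic, strongly canceling operators that are not $\mathbb C$-elliptic.

**Methods.** Theorems 1 and 2 rest on a new Nikolskii inequality for nonnegative functions with spectrum near an algebraic cone. Theorem 3 rests on a corona decomposition and an $L^2$ bound for X-ray transforms. We borrow the following ideas.

- The growth of the $L^1$ norm across scales pays for changes in the direction of $f$ [ASW, St1].
- The equation can be projected to a subspace on which it is elliptic [ADHR].
- Errors can be absorbed when a field takes values in a narrow cone [ADHRS].
- $L^2$ bounds for projections control mass in cones [MO, CT].

**Notation.** We write $B_r=B(0,r)$ and $\operatorname{spec}g=\operatorname{supp}\hat g$. Kernels are dilated by $k_t=t^{-n}k(\cdot/t)$. For a unit vector $\omega$, let $\pi_\omega$ be the projection onto $\omega^\perp$ and put
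$$X_\omega g(y)=\int_{\mathbb R}g(y+s\omega)\,ds\qquad(y\in\omega^\perp).$$
The Fourier transform of $X_\omega g$ is the restriction of $\hat g$ to $\omega^\perp$.

## 2. Nonnegative functions with spectrum near a cone

For a homogeneous polynomial $p$ of degree $q\ge2$, put
$$\Sigma_p(a,R)=\{\xi:\ |\xi|\le R,\ |p(\xi)|\le a(a+|\xi|)^{q-1}\}.$$

**Proposition 5.** *Let $n,d\ge0$. Let $\mathcal F$ be a compact set of real homogeneous polynomials of degree $q$ on $\mathbb R^n$, none of which vanishes on a subspace of dimension $d+1$. For every $\varepsilon>0$,*
$$\|\nu\|_2\le C_{\mathcal F,\varepsilon}R^{d/2+\varepsilon}\|\nu\|_1$$
*whenever $p\in\mathcal F$, $R\ge1$, $0\le\nu\in L^1$ and $\operatorname{spec}\nu\subset\Sigma_p(1,R)$.*

By the mean value theorem there is $C_1=C_1(\mathcal F)$ such that
$$\Sigma_p(1,R)+\overline{B_1}\subset\Sigma_p(C_1,C_1R)=C_1\Sigma_p(1,R).\tag{2.1}$$
By dilation, the proposition applies to this larger set too.

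Fix an even Schwartz function $w\ge0$ with $\operatorname{spec}w\subset B_1$ and $w\ge1$ on $B_{\sqrt n+1}$.

*Proof.* We induct on $n$. Let $K(R)$ be the supremum of $\|\nu\|_2/\|\nu\|_1$. Plancherel's theorem gives $K(R)\lesssim R^{n/2}$, which settles the case $n\le d$.

Let $n>d$, so that $0\notin\mathcal F$. The restrictions of members of $\mathcal F$ to hyperplanes form a compact family to which the induction hypothesis applies. Let $L\ge2$ be a constant to be chosen, let $R$ be large, and put $R_0=R^{1-1/q}$.

*Step 1: flat pieces.* Call a set $S$ *flat at scale $\rho$* if there is a unit vector $v$ such that
$$|v\cdot(\xi-\xi')|\le\rho/L\qquad\text{whenever }\xi,\xi'\in S,\ |\xi-\xi'|\le\rho.$$
We claim that $\Sigma_p(1,R)$ can be partitioned into at most $C_L(\log R)^{q+1}$ Borel sets, each flat at all but $C_L$ of the scales $\rho=RL^{-j}\in[R_0,R]$.

Let $M$ be a large multiple of $L$. Classify the points $\xi$ by the following data:

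- for $0\le i\le q$, the power of two $\lambda_i$ with $\lambda_i\le1+|\nabla^ip(\xi)|<2\lambda_i$;
- for $1\le i\le q$, a multi-index $\gamma_i$ of length $i-1$ that maximizes $|\nabla\partial^{\gamma_i}p(\xi)|$;
- the direction $v_i$ of this gradient, up to an error $1/M$ (chosen arbitrarily if the gradient vanishes).

The number of classes is as claimed. Fix a class $S$. Unless $\log\rho$ lies in one of at most $q^2$ intervals of length at most $2\log M$, one of the numbers $\lambda_i\rho^i$ exceeds all the others by the factor $M$.

Suppose this happens at some $\rho\ge R_0$. Since $\lambda_0\lesssim R^{q-1}\le\lambda_q\rho^q$, the dominant index satisfies $i\ge1$. Also $|\nabla^ip|\gtrsim\lambda_i$ on $S$. For $i=q$ this follows from compactness, and for $i<q$ it follows from $\lambda_i\ge M$.

For $\xi,\xi'\in S$ with $|\xi-\xi'|\le\rho$, Taylor's formula for $\partial^{\gamma_i}p$ gives
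$$|\nabla\partial^{\gamma_i}p(\xi)\cdot(\xi'-\xi)|\lesssim\lambda_{i-1}+\sum_{j>i}\lambda_j\rho^{j-i+1}\lesssim\lambda_i\rho/M.$$
Hence $|v_i\cdot(\xi'-\xi)|\lesssim\rho/M$, which proves the claim.

*Step 2: the gain at a flat scale.* Fix a piece $S$. Define $g$ by $\hat g=1_S\hat\nu$, and put $G=|g|^2$. Then $\hat G$ vanishes outside $S-S$.

The kernel $\Theta=w*(1+|\cdot|)^{-2n}$ has spectrum in $B_1$ and is comparable to $(1+|x|)^{-2n}$. Set
$$G^{(\rho)}=\Theta_{1/\rho}*G,\qquad Y(\rho)=\int\nu\sqrt{G^{(\rho)}}.$$
We have $G^{(\rho)}(x)\lesssim(1+\rho|x-y|)^{2n}G^{(\rho)}(y)$. For $\rho'\ge\rho$, this and the size of $\Theta$ give
$$w_{1/\rho'}*\sqrt{G^{(\rho)}}\approx\sqrt{G^{(\rho)}},\qquad\Theta_{1/\rho}*G^{(\rho')}\lesssim G^{(\rho)},\qquad G^{(\rho')}\lesssim(\rho'/\rho)^nG^{(\rho)}.\tag{2.2}$$
We claim that if $S$ is flat at a scale $\rho\ge L$, then
$$Y(\rho)\le C_\varepsilon L^{d/2+\varepsilon}\,Y(\rho/L),\tag{2.3}$$
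with $C_\varepsilon$ independent of $L$.

Dilate so that $\rho=L$. The spectrum of $\nu$ still lies in $\Sigma_p(1,\infty)$. For $z\in\mathbb Z^n$ put
$$\nu^z=w(\cdot-z)\,(w_{1/L}*\nu),\qquad G^z=X_v\big(\Theta(\cdot-z)G^{(L)}\big).$$
The function $X_v\nu^z$ is nonnegative. By (2.1), the induction hypothesis and (2.2),
$$\|X_v\nu^z\|_2\le C_\varepsilon L^{d/2+\varepsilon}\|\nu^z\|_1,\qquad\|G^z\|_1\lesssim G^{(1)}(z).$$

By flatness, $G^{(L)}$ has spectrum in $\{|\xi\cdot v|\le1\}$. It is therefore reproduced by convolution along $v$ with a fixed Schwartz function. Consequently $G^{(L)}(x)\lesssim G^z(\pi_vx)$ for $x\in z+[0,1)^n$. By (2.2) and Cauchy–Schwarz,
$$\begin{aligned}Y(L)&\lesssim\int(w_{1/L}*\nu)\sqrt{G^{(L)}}\lesssim\sum_z\int_{v^\perp}X_v\nu^z\,\sqrt{G^z}\\&\lesssim C_\varepsilon L^{d/2+\varepsilon}\sum_z\|\nu^z\|_1\sqrt{G^{(1)}(z)}.\end{aligned}$$
Since $\sum_zw(x-z)\sqrt{G^{(1)}(z)}\lesssim\sqrt{G^{(1)}(x)}$, the last sum is $\lesssim Y(1)$ by (2.2). This proves (2.3).

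*Step 3: iteration.* Choose $L$ so that $C_\varepsilon\le L^\varepsilon$. Apply (2.3) at the flat scales, and the last bound in (2.2) at the boundedly many other scales. This gives
$$Y(R)\lesssim(R/R_0)^{d/2+2\varepsilon}\,Y(R_0).$$
Since $G$ has spectrum in $\overline{B_{2R}}$, we have $G\lesssim G^{(R)}$. Thus
$$\|g\|_2^2=\int\nu\bar g\le\int\nu|g|\lesssim Y(R).$$
On the other hand, (2.2) and Cauchy–Schwarz give
$$Y(R_0)\lesssim\|w_{1/R_0}*\nu\|_2\,\|g\|_2\lesssim K(R_0)\|\nu\|_1\|g\|_2.$$
Summing over the pieces, we obtain
$$K(R)\lesssim(\log R)^{q+1}R^{(d/2+2\varepsilon)/q}K(R^{1-1/q}).$$
The finite number $\gamma=\limsup_{R\to\infty}\log K(R)/\log R$ therefore satisfies
$$\gamma\le\frac{d/2+2\varepsilon}{q}+\Big(1-\frac1q\Big)\gamma.$$
As $\varepsilon$ is arbitrary, $\gamma\le d/2$. ∎

## 3. Proofs of Theorems 1 and 2

Let $P_t$ be the Poisson kernel. Write $f_t=P_t*f$ and $\mu_t=P_t*\mu$, and let $\|f\|$ be the total variation of $f$.

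**Lemma 6.** *Let $\beta>d$. There is $C_0$ such that, for every $\tau\in(0,\frac12)$, there is $\sigma\in(0,\tau)$ with*
$$\|f_\tau\|_{L^2(B_1)}\le C_0\tau^{-\beta/2}|f_1(0)|+\sigma^{-1}\Big(P_{1-\sigma}*|f_\sigma|(0)-|f_1(0)|+\|\mathcal Cf_\tau\|_{L^1(B_1)}\Big)$$
*for all finite vector measures $f$.*

*Proof.* The bracket is nonnegative. Suppose that the assertion fails for given $C_0$ and $\tau$. Then there are $\sigma_j\to0$ and measures $f^j$ with
$$\|f^j_\tau\|_{L^2(B_1)}=1,\qquad|f^j_1(0)|\le\tau^{\beta/2}/C_0,$$
whose brackets tend to zero.

The harmonic functions $U^j(x,t)=P_{t-\sigma_j}*|f^j_{\sigma_j}|(x)$ dominate $|f^j_t(x)|$ and are bounded at $(0,1)$. By Harnack's inequality, along a subsequence, $U^j\to U$ and $f^j_t(x)\to F(x,t)$ locally smoothly in the upper half-space. We have $|F|\le U$, with equality at $(0,1)$.

Choose a unit vector $\theta$ with $F(0,1)=\theta U(0,1)$. The nonnegative harmonic function $U-\theta\cdot F$ vanishes at $(0,1)$, and hence everywhere. Therefore $F=\theta U$.

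Put $h=U(\cdot,\tau)\ge0$. We have $\mathcal C(\theta h)=0$ on $B_1$, and on all of $\mathbb R^n$ by analyticity. Fatou's lemma gives $P_{1-\tau}*h(0)\le U(0,1)$. So $h$ is tempered and $\|wh\|_1\lesssim U(0,1)$.

The spectrum of $h$ lies in the zero set of $p_\theta(\xi)=|\mathcal C(\xi)\theta|^2$. By the definition of $d$, Proposition 5 applies to the family $\{p_\theta:|\theta|=1\}$. Harnack's inequality gives $h\lesssim w_\tau*(wh)$ on $B_1$. Using (2.1), we conclude that
$$1=\|h\|_{L^2(B_1)}\le C\tau^{-\beta/2}U(0,1)\le C/C_0,$$
where $C$ is independent of $\tau$. This is a contradiction if $C_0>C$. ∎

**Proposition 7.** *Let $d<\alpha<n$ and $[\mu]_{n-\alpha}\le1$. For every finite vector measure $f$ and every $t_0>0$,*
$$\int_0^{t_0}\!\!\int|f_t|\,t^\alpha\mu_t\,dx\,\frac{dt}t\lesssim\|f\|+\int_0^{t_0}t^m\|\mathcal Cf_t\|_1\,\frac{dt}t.\tag{3.1}$$

*Proof.* The growth condition gives $t^\alpha\mu_t\lesssim1$. It therefore suffices to bound $\int_0^{t_0}J(t)\,dt/t$, where
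$$J(t)=\int|f_t|\,(t^\alpha\mu_t)^{1/2}dx\lesssim\|f\|.$$
For $\tau<\frac12$, the mean of $\mu_{\tau t}$ over $B(x,t)$ is $\lesssim P_{(1-\tau)t}*\mu_{\tau t}(x)=\mu_t(x)$. Averaging over balls and applying Cauchy–Schwarz gives
$$J(\tau t)\lesssim\tau^{\alpha/2}\int\Big(t^{-n}\int_{B(x,t)}|f_{\tau t}|^2\Big)^{1/2}(t^\alpha\mu_t(x))^{1/2}\,dx.$$
Apply Lemma 6, translated and dilated, with $d<\beta<\alpha$. Its main term contributes $C\tau^{(\alpha-\beta)/2}J(t)$. For a fixed small $\tau$ we obtain
$$J(\tau t)\le\tfrac12J(t)+C\big(\|f_{\sigma t}\|_1-\|f_t\|_1+t^m\|\mathcal Cf_{\tau t}\|_1\big).$$

Integrate over $(t_1,t_0)$ against $dt/t$. The difference of $L^1$ norms telescopes to at most $\|f\|\log(1/\sigma)$. The integrals of $J(\tau t)$ and $J(t)$ differ by at most $C\|f\|$. Absorb the term $\frac12J$ and let $t_1\to0$. ∎

**Proof of Theorem 1.** Multiplication by a cutoff preserves the form of the equation. We may therefore assume that all the measures are finite and defined on $\mathbb R^n$. Then $t^m\|\mathcal Cf_t\|_1\le Ct$ for $t\le1$. With $\alpha=n-s$ and $t_0=1$, the left side of (3.1) is thus finite whenever $[\mu]_s<\infty$.

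Suppose that $|f|$ charges an $\mathcal H^s$-null set. Write $f=\theta|f|$ and let $\eta=\eta(n)$ be small. By Besicovitch differentiation and Egorov's theorem, there are $r_0>0$ and a compact set $K$ with $\mathcal H^s(K)=0<|f|(K)$ such that
$$\int_{B(x,r)}|\theta-\theta(x)|\,d|f|\le\eta|f|(B(x,r))\qquad(x\in K,\ r\le r_0).$$
Since $P_t$ is radially decreasing, it follows that
$$P_t*\big(|\theta-\theta(x)|\,|f|\big)(x)\le\eta\,P_t*|f|(x)+C't\qquad(x\in K).$$
The kernels $P_t(x-\cdot)$ and $P_t(y-\cdot)$ are comparable when $|x-y|\le\sqrt n\,t$. Hence
$$|f_t(y)|\ge c\,P_t*|f|(x)-C''t\qquad(x\in K,\ |x-y|\le\sqrt n\,t).\tag{3.2}$$

Given $\delta>0$, cover $K$ by finitely many disjoint dyadic cubes $Q_i$ that meet $K$ and whose sides satisfy $\sum\ell_i^s<\delta$. If a dyadic cube $Q$ has $\sum_{Q_i\subset Q}\ell_i^s>\ell(Q)^s$, replace these cubes by $Q$. After finitely many replacements no such $Q$ remains. The measure $\mu^\delta=\sum\ell_i^{s-n}1_{Q_i}\,dx$ then satisfies
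$$\mu^\delta(B(x,r))\lesssim\min(r^s,\ \delta,\ C_\delta r^n).$$
If $\delta_j\to0$ fast enough, the ratios $r^{-s}\mu^{\delta_j}(B(x,r))$ are at most $2^{-j}$ outside pairwise disjoint intervals of radii. Thus $\mu=\sum_j\mu^{\delta_j}$ has $[\mu]_s<\infty$.

For $y\in Q_i$ and $\ell_i\le t\le2\ell_i$ we have $t^\alpha\mu^\delta_t(y)\gtrsim1$. For the same $y$ and $t$, (3.2) gives $|f_t(y)|\ge c\,\ell_i^{-n}|f|(Q_i)-C''t$. So each $\mu^{\delta_j}$ contributes at least $c|f|(K)-o(1)$ to the left side of (3.1). That side is therefore infinite, a contradiction. ∎

**Proof of Theorem 2.** Let $M$ be the symbol of $T$ and put $\hat k(\xi)=M(\xi)|\xi|^Ne^{-|\xi|}$. For large $N$ we have $|k|\lesssim P_1$, and
$$Tf=c\int_0^\infty t^\alpha k_t*f_t\,\frac{dt}t.$$
The inequality follows from (3.1) with $t_0\to\infty$.

Now suppose that $\mathcal C$ has constant rank and $0<\alpha\le d$. The orthogonal projection $\Pi(\xi)$ onto $\ker\mathcal C(\xi)$ is smooth for $\xi\ne0$. Choose a $d$-dimensional subspace $H$ and a unit vector $\theta$ with $\mathcal C(\xi)\theta=0$ on $H$. Write $\xi=(\xi',\xi'')\in H\times H^\perp$.

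Take even real functions $\hat\phi\in C_c^\infty(H\setminus\{0\})$ and $0\ne\hat\psi\in C_c^\infty(H^\perp)$. Define $\mathcal C$-free Schwartz fields by
$$\hat f(\xi)=\hat\phi(\xi')\,\hat\psi(\xi''/\epsilon)\,\Pi(\xi)\theta.$$
Let $\mu=\mu'\times\mathcal L^{n-d}$, where $\mu'=|x'|^{-\alpha}dx'$ if $\alpha<d$ and $\mu'=\delta_0$ if $\alpha=d$. Then $[\mu]_{n-\alpha}<\infty$.

As $\epsilon\to0$, the functions $\epsilon^{d-n}f(x',x''/\epsilon)$ converge in the Schwartz class to $\theta\phi\psi$. The same rescalings of $I_\alpha f$ converge to $\theta(I_\alpha\phi)\psi$. The trace inequality would therefore imply
$$\Big|\int_H\hat\phi(\xi')|\xi'|^{-d}\,d\xi'\Big|=c\,\Big|\int_HI_\alpha\phi\,d\mu'\Big|\le C\|\phi\|_1.$$
Take $\hat\phi=\zeta(\cdot/R)-\zeta$, where $\zeta\in C_c^\infty(H)$ is radial and equals $1$ near $0$. The left side grows like $\log R$, while the right side stays bounded. ∎

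## 4. Proof of Theorem 3

The letters used in Sections 2 and 3 are now free again.

### 4.1. Preliminaries

We may assume that $k=1$. Indeed, write $Au$ as a first-order operator applied to $U=(\partial^\gamma u)_{|\gamma|=k-1}$, and append the expressions $\partial_iU_\gamma-\partial_jU_{\gamma'}$ for $\gamma+e_i=\gamma'+e_j$. At a complex frequency $\xi\ne0$, the vanishing of the appended symbols forces $U_\gamma=\xi^\gamma v$ for some $v$. The new operator is therefore $\mathbb C$-elliptic.

We use two results of Smith [Sm]; for the first, see also [GRV, Proposition 3.2].

**(S1)** There is $N$ such that each $\partial^\gamma u$ with $|\gamma|=N$ is a homogeneous constant-coefficient operator applied to $Au$.

**(S2)** If $v$ is Lipschitz on a bounded connected Lipschitz domain $O$, there is a polynomial $p$ with $Ap=0$ and $\|v-p\|_{L^\infty(O)}\le C_O\|Av\|_{L^\infty(O)}$. This is Korn's inequality in $W^{1,q}(O)$ for some $q>n$, followed by Morrey's inequality.

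Call $\varphi\in C_c^\infty$ *reproducing* if it has integral one and its moments of orders $1,\dots,N-1$ vanish. Every open ball $B$ supports such a function. A function in $C_c^\infty(B)$ whose moments of order less than $N$ vanish is a sum of $N$-th derivatives of functions in $C_c^\infty(B)$. So if $\varphi,\varphi'\in C_c^\infty(B)$ are reproducing, (S1) gives matrix kernels $k,\tilde k\in C_c^\infty(B)$ with
$$\partial_t(\varphi_t*u)=k_t*Au,\qquad\varphi_t*u-\varphi'_t*u=t\,\tilde k_t*Au.\tag{4.1}$$

For every $\varepsilon>0$ there is a reproducing $\varphi\in C_c^\infty(B_1)$ with $\varphi\ge-\varepsilon$. To construct it, take a highly concentrated nonnegative mollifier and cancel its small moments with fixed test functions.

**Lemma 8.** *There are $b\in(0,\frac1{20})$ and a finite set of unit vectors $\omega_0$ with the following property. For each unit vector $\theta$ in the target of $A$, one of these $\omega_0$ satisfies*
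$$b\,\|X_\omega\sigma\|_2\le\|X_\omega r\|_2\qquad\text{for all }\omega\in\mathcal U:=\{\omega\in S^{n-1}:|\omega-\omega_0|\le20b\},$$
*whenever $Av=\theta\sigma+r$, where $v$ is Lipschitz, $\sigma$ is scalar and bounded, and both have compact support.*

*Proof.* The complex tensors $z\otimes\xi$ with $A(\xi)z=\theta$ form an affine algebraic set. It is bounded, because $|A(\xi)z|\ge c|\xi||z|$, and is therefore finite. So $\theta\in\operatorname{im}A(\xi)$ for only finitely many real directions $\xi$, a fact also proved in [A].

Choose $\omega_0$ orthogonal to none of these directions. By continuity, there is $b>0$ such that $\operatorname{dist}(\theta,\operatorname{im}A(\xi))\ge b$ whenever $\omega\in\mathcal U$ and $0\ne\xi\perp\omega$. After decreasing $b$, this persists for nearby $\theta$. Compactness then gives a single $b$ and finitely many $\omega_0$.

For $\xi\ne0$, the vector $\theta\hat\sigma(\xi)+\hat r(\xi)$ lies in the complexified image of $A(\xi)$. Hence $b|\hat\sigma|\le|\hat r|$ on $\omega^\perp$, and Plancherel's theorem finishes the proof. ∎

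We choose small parameters $\varepsilon,a,\kappa,\eta,\Lambda^{-1},\delta$ in this order, depending only on $A$. The choice of $\varepsilon$ fixes a reproducing $\varphi\in C_c^\infty(B_1)$ with $\varphi\ge-\varepsilon$. Constants $C_n$ depend only on $n$, and constants $C_\varphi$ only on $A$ and $\varphi$. Implicit constants may depend on $A,\varepsilon,a,\kappa,\eta$, but on nothing else.

Fix $u\in C_c^\infty$ and $\mu$ with $[\mu]_{n-1}\le1$. Put $f=Au$ and $u_t=\varphi_t*u$.

### 4.2. A corona decomposition

Write $f(Q)=\int_Qf$, and let $\lambda Q$ be the concentric dilate of a cube $Q$. For a dyadic cube $Q$ define
$$m(Q)=\sum_{i\ge0}2^{-i-1}\sum_{\substack{Q'\subset Q\\ \ell(Q')=2^{-i}\ell(Q)}}|f(Q')|,\qquad\Delta(Q)=m(Q)-|f(Q)|\ge0.$$
Then $m(Q)\le\int_Q|f|$ and $\Delta(Q)=\sum_{Q'\text{ child of }Q}m(Q')-m(Q)$. By telescoping, $\sum_Q\Delta(Q)\le\|f\|_1$. Expanding $f$ in martingale differences on $Q$ gives
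$$\Big|\int_Q\psi\,\big(f-f(Q)/|Q|\big)\Big|\le C_n\|\nabla\psi\|_\infty\,\ell(Q)\,m(Q).\tag{4.2}$$

Fix a large integer $J$, and let $\mathcal D$ consist of the dyadic cubes with $2^{-J}\le\ell(Q)\le2^J$. Put
$$\Gamma(Q)=\sum_{\substack{Q'\subset11Q\\ \ell(Q')=\ell(Q)}}|f(Q')|-|f(11Q)|\ge0.$$
After translating the grid, we may assume that $\sum_{\mathcal D}\Gamma(Q)\le4\cdot16^n\|f\|_1$.

To see this, note that $\Gamma(Q)$ can only increase if $11Q$ is enlarged to a block of $16^n$ cubes. Let
$$\Phi(s)=s^{-n}\int|f(x+[0,s)^n)|\,dx\le\|f\|_1.$$
The average of $\sum_{\ell(Q)=s}\Gamma(Q)$ over translations in $[0,2^J)^n$ is then at most $16^n(\Phi(s)-\Phi(16s))$. These bounds telescope over dyadic $s$.

For $Q\in\mathcal D$ set
$$D(Q)=\Gamma(Q)+\sum\big\{\Delta(I):\ I\text{ dyadic},\ \kappa\ell(Q)\le\ell(I)\le\ell(Q),\ \operatorname{dist}(I,Q)\le\ell(Q)/\kappa\big\}.$$
For a family $S$ of cubes, write $D(S)=\sum_{Q\in S}D(Q)$. We have $D(\mathcal D)\lesssim\|f\|_1$.

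Now run through $\mathcal D$ from small cubes to large ones. Let $S(Q)$ consist of the cubes of $\mathcal D$ contained in $Q$, including $Q$ itself, that lie in no previously selected top. Select $Q$ as a *top* if
$$D(S(Q))\ge\delta|f(11Q)|\qquad\text{or}\qquad\ell(Q)=2^J.$$
The trees $S(R)$, with $R$ a top, partition $\mathcal D$. Therefore
$$\sum_{R\text{ top}}\big(|f(11R)|+D(S(R))\big)\lesssim\delta^{-1}\|f\|_1.\tag{4.3}$$

Fix a tree $S=S(R)$ and define the positive 1-Lipschitz function
$$h(x)=\min_{Q\in S}\big(\ell(Q)+\operatorname{dist}(x,Q)\big).$$
Call a dyadic cube $I$ *coarse* if $\ell(I)>\kappa\inf_Ih$. The maximal cubes that are not coarse form a partition $\mathcal P$ of $\mathbb R^n$. Put
$$g=\sum_{I\in\mathcal P}\frac{f(I)}{|I|}1_I,\qquad\nu=\sum_{I\in\mathcal P}\frac{m(I)}{|I|}1_I\ge|g|.$$
We identify nonnegative functions with measures.

Suppose that $\psi\in C_c^1(B(z,t))$ and $\kappa h(z)\le t/(2\sqrt n)$. The cubes of $\mathcal P$ that meet $B(z,t)$ have side at most $\kappa(h(z)+t)$ and lie in $B(z,2t)$. So (4.2) gives
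$$\begin{aligned}\Big|\int\psi(f-g)\Big|&\le C_n\kappa\,(h(z)+t)\,\|\nabla\psi\|_\infty\,\nu(B(z,2t)),\\ \Big|\int\psi f\Big|&\le C_nt\,\|\nabla\psi\|_\infty\,\nu(B(z,2t)).\end{aligned}\tag{4.4}$$

**Lemma 9.** *We have $\nu(11R)\le|f(11R)|+2D(S)$. For each $Q_0\in S\setminus\{R\}$ there is a unit vector $\theta$ with*
$$\int_{11Q_0}|g-\theta\nu|\le C_n\sqrt\delta\;\nu(23Q_0).$$

*Proof.* Let $Q_0\in S$. Since $\kappa$ is small, every dyadic cube $Q'\subset23Q_0$ of side $\ell(Q_0)$ is coarse. For such a cube, telescoping gives
$$\nu(Q')=m(Q')+\sum_{I\subset Q'\text{ coarse}}\Delta(I)\le|f(Q')|+2\sum_{I\subset Q'\text{ coarse}}\Delta(I).$$

Consider a coarse cube $I\subset11Q_0$ with $\ell(I)\le\ell(Q_0)$. If $\ell(I)\ge\kappa\ell(Q_0)$, then $\Delta(I)$ is a term of $D(Q_0)$. Otherwise there is $Q\in S$ with
$$\ell(Q)+\operatorname{dist}(Q,I)<\ell(I)/\kappa<\ell(Q_0).$$
If $\ell(Q)<\ell(I)$, replace $Q$ by its ancestor of side $\ell(I)$. Then $\Delta(I)$ is a term of $D(Q)$, and $Q\subset13Q_0$. It follows that
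$$\nu(11Q_0)-|f(11Q_0)|\le2\sum\big\{D(S(Q_1)):\ Q_1\in S,\ Q_1\subset13Q_0,\ \ell(Q_1)=\ell(Q_0)\big\}.$$

For $Q_0=R$ this is the first assertion. For $Q_0\ne R$, no $Q_1$ in the sum is a top, so
$$D(S(Q_1))<\delta|f(11Q_1)|\le\delta\,\nu(23Q_0).$$
Let $\theta$ be the direction of $f(11Q_0)=\int_{11Q_0}g$. Then $\int_{11Q_0}(\nu-\theta\cdot g)\le C_n\delta\,\nu(23Q_0)$. To conclude, use $|g-\theta\nu|^2\le2\nu(\nu-\theta\cdot g)$ and Cauchy–Schwarz. ∎

### 4.3. Mass in tubes

Fix $Q_0\in S\setminus\{R\}$ and rescale so that $\ell(Q_0)=1$. Take $\theta$ from Lemma 9, and $\omega_0,\mathcal U$ from Lemma 8. Put
$$\nu_0=\nu1_{11Q_0},\qquad e=|g-\theta\nu|1_{11Q_0},\qquad\mathfrak m=\nu(11Q_0).$$

By the one-third trick, there are $3^n$ dyadic grids such that every ball lies in a cube of comparable size from one of them. Let $E_1$ be the union of the cubes $I$ in these grids with $e(I)>\eta\,\nu_0(I)$. By Lemma 9,
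$$\nu_0(E_1)\le C_n\eta^{-1}\sqrt\delta\;\nu(23Q_0).\tag{4.5}$$

Assume for the rest of §4.3 that $G=3Q_0\setminus E_1$ is nonempty. Define
$$\rho=\max\big(h,\operatorname{dist}(\cdot,G)\big),\qquad s=a\rho.$$
The function $s$ is $a$-Lipschitz and bounded away from zero. It is at least $a$ outside $5Q_0$ and, for small $a$, at most $\frac14$ on $11Q_0$. Smooth $\nu_0$ at this variable scale:
$$\tilde\nu=\int\frac{1_{B(y,s(y))}}{|B(y,s(y))|}\,d\nu_0(y).$$
Let $T_\omega(y,t)$ be the tube of radius $t$ around the line $y+\mathbb R\omega$, and put
$$V(y)=\int_{\mathcal U}\ \sup_{t\ge s(y)}t^{1-n}\,\tilde\nu(T_\omega(y,t))\,d\omega.$$

**Lemma 10.** $\displaystyle\int V\,d\nu_0\lesssim\mathfrak m^2$.

*Proof.* Fix $\omega\in\mathcal U$ and write $X=X_\omega$, $\pi=\pi_\omega$. For $\psi\ge0$ on $\omega^\perp$ put
$$\mathcal M\psi(y)=\sup_{t\ge s(y)}t^{1-n}\int_{|z-\pi y|<t}\psi(z)\,dz,\qquad\mathcal N=\sup_{\|\psi\|_2\le1}\int\mathcal M\psi\,d\nu_0.$$
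The number $\mathcal N$ is finite because $\inf s>0$. By duality, $\|X\tilde\nu\|_2\le C_n\mathcal N$. The supremum in the definition of $V$ equals $\mathcal M(X\tilde\nu)(y)$, so its $\nu_0$-integral is at most $C_n\mathcal N^2$. It therefore suffices to prove that $\mathcal N\lesssim\mathfrak m$.

*Step 1: the error $e$ is small.* Suppose that $x\in11Q_0$ and $\mathcal M\psi(x)>\lambda$. Choose a cube $I_x\supset B(x,2\rho(x))$ of comparable size from one of the grids. It meets $G$, so $e(I_x)\le\eta\,\nu_0(I_x)$. Enlarging the radius in the definition of $\mathcal M$ by a factor $C_n/a$ shows that $\mathcal M\psi>c_a\lambda$ on $I_x$.

Passing to maximal cubes in each grid, we obtain
$$e(\{\mathcal M\psi>\lambda\})\le3^n\eta\,\nu_0(\{\mathcal M\psi>c_a\lambda\}).$$
Integration in $\lambda$ gives
$$\int\mathcal M\psi\,de\le C_a\eta\int\mathcal M\psi\,d\nu_0.\tag{4.6}$$

*Step 2: a regularization of $u$.* Let $v(x)=u_{s(x)}(x)$. This function is locally Lipschitz, and by (4.1),
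$$Av(x)=\varphi_{s(x)}*f(x)+A(\nabla s(x))\,\big(k_{s(x)}*f(x)\big)\qquad\text{a.e.}$$
Put $\sigma(x)=(\varphi^+)_{s(x)}*\nu(x)$ and $r=Av-\theta\sigma$. We apply (4.4) with $t=s(x)\ge ah(x)$, and use $\varphi\ge-\varepsilon$. If $C_\varphi(a+\kappa/a)\le\varepsilon$, then on $9Q_0$
$$|r(x)|\le s(x)^{-n}\int_{B(x,2s(x))}\big(2\varepsilon\,\nu_0+C_\varphi e\big).\tag{4.7}$$

On $9Q_0\setminus7Q_0$ we have $s\ge a$, and hence $|Av|\lesssim\mathfrak m$. By (S2) there is a polynomial $p$ with $Ap=0$ and $|v-p|\lesssim\mathfrak m$ on this set. Choose a smooth cutoff with $1_{7Q_0}\le\chi\le1_{9Q_0}$. Then
$$A(\chi(v-p))=\theta\chi\sigma+\chi r+O(\mathfrak m)1_{9Q_0}.$$
By Lemma 8,
$$b\,\|X(\chi\sigma)\|_2\le\|X(\chi|r|)\|_2+C\mathfrak m.$$

If $|x-y|\le2s(x)$, then $\frac12\le s(x)/s(y)\le2$. So (4.7) and Fubini's theorem give
$$\int\psi\,X(\chi|r|)\le C_n\int\mathcal M\psi\;d(\varepsilon\nu_0+C_\varphi e).$$
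Together with (4.6), this yields
$$b\,\|X(\chi\sigma)\|_2\le C_n(\varepsilon+C_\varphi C_a\eta)\,\mathcal N+C\mathfrak m.\tag{4.8}$$

*Step 3: absorption.* Let $M$ be the Hardy–Littlewood maximal operator on $\omega^\perp$. Since $\int\varphi^+\ge1$ and $s$ is $a$-Lipschitz, we have
$$\int(\varphi^+)_{s(x)}(x-y)\,dx\ge\tfrac12$$
for every $y$, once $a$ is small in terms of $\varphi$.

If $y\in5Q_0$, every $x$ that contributes to this integral has $\chi(x)=1$ and $\mathcal M\psi(y)\le C_nM\psi(\pi x)$. If $y\notin5Q_0$, then $\mathcal M\psi(y)\le C_a\|\psi\|_2$. Hence
$$\int\mathcal M\psi\,d\nu_0\le C_n\int M\psi\;X(\chi\sigma)+C_a\mathfrak m\|\psi\|_2.$$
By the maximal theorem, $\mathcal N\le C_n\|X(\chi\sigma)\|_2+C_a\mathfrak m$.

Now insert (4.8). Choose $\varepsilon$ small in terms of $n$ and $b$, and later choose $\eta$ small in terms of $\varphi$ and $a$. The multiple of $\mathcal N$ on the right can then be absorbed, so $\mathcal N\lesssim\mathfrak m$. ∎

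**Lemma 11.** *Let $x\in Q\in S$ with $Q\subset Q_0$, and let $\ell(Q)/2\le t\le\ell(Q)$. For every $y\in G\cap25Q$,*
$$|u_t(x)-u_1(x)|\lesssim V(y)+\mathfrak m.$$

*Proof.* We have $h(x)\le2t$ and $\rho(x)\le C_nt$. For small $a$, it follows that $s(y)\le t$, and that $s\le b\tau$ on $B(x,2\tau)$ whenever $t\le\tau\le1$. These balls lie in $11Q_0$.

Take a reproducing $\varphi'\in C_c^\infty(B(-\omega_0/2,b))$, fixed once for each of the finitely many $\omega_0$. Put $u'_\tau=\varphi'_\tau*u$. For $t\le\tau\le1$, (4.1) and (4.4) give
$$|u_\tau(x)-u'_\tau(x)|\lesssim\tau^{1-n}\nu(B(x,2\tau))\le\tau^{1-n}\tilde\nu(B(x,3\tau)),\tag{4.9}$$
$$|\partial_\tau u'_\tau(x)|\lesssim\tau^{-n}\nu\big(B(x+\tfrac\tau2\omega_0,2b\tau)\big)\le\tau^{-n}\tilde\nu\big(B(x+\tfrac\tau2\omega_0,3b\tau)\big).$$

A point $z$ of the last ball satisfies $\tau/4\le|z-x|\le\tau$, and the direction of $z-x$ is within $12b$ of $\omega_0$. Let $Z$ be the set of all $z$ with such a direction and with $|z-x|\ge t/4$.

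For $z\in Z$, consider the unit vectors $\omega$ within $bt/|z-x|$ of the direction of $z-x$. They all belong to $\mathcal U$ and satisfy $z\in T_\omega(x,t)$. Therefore
$$\int_t^1|\partial_\tau u'_\tau(x)|\,d\tau\lesssim\int_Z\frac{d\tilde\nu(z)}{|z-x|^{n-1}}\lesssim\int_{\mathcal U}t^{1-n}\tilde\nu(T_\omega(x,t))\,d\omega.$$

Both $T_\omega(x,t)$ and $B(x,3t)$ lie in $T_\omega(y,C_nt)$. So the last integral is $\lesssim V(y)$, and so is (4.9) at $\tau=t$. At $\tau=1$, (4.9) is $\lesssim\mathfrak m$. ∎

### 4.4. Summation

For $x\in Q\in S$, let $\mathcal I_Q(x)$ be the union of the intervals $[\ell(Q')/2,\ell(Q')]$ over all $Q'\in S$ with $x\in Q'\subset Q$. This union is an interval. Define
$$\Xi(Q)=\int_Q\ \sup_{t,t'\in\mathcal I_Q(x)}|u_t(x)-u_{t'}(x)|\,d\mu(x).$$
By (4.1) and (4.4),
$$|\partial_tu_t(x)|\lesssim t^{-n}\nu(5Q)\qquad(x\in Q\in S,\ \ell(Q)/2\le t\le\ell(Q)).\tag{4.10}$$

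Keep the cube $Q_0$ of §4.3. Let $E_2=\{V>\Lambda\mathfrak m\}$, or $E_2=\emptyset$ if $G$ is empty, and put $E=3Q_0\cap(E_1\cup E_2)$. Let $\mathcal W$ be the family of maximal cubes $W\in S$ with $W\subset Q_0$ and $25W\subset E$. These are proper subcubes of $Q_0$.

By maximality, $\ell(W)\le\operatorname{dist}(x,E^c)\le C_n\ell(W)$ for $x\in23W$. So the cubes $23W$ have overlap at most $C_n$. By (4.5) and Lemma 10,
$$\sum_{W\in\mathcal W}\nu(23W)\le C_n\nu(E)\le C\big(\sqrt\delta+\Lambda^{-1}\big)\nu(23Q_0)\le\tfrac12\nu(23Q_0).\tag{4.11}$$
The last inequality fixes $\Lambda$ and $\delta$.

Suppose that $Q\in S$, $Q\subset Q_0$, lies in no cube of $\mathcal W$. Then $25Q\not\subset E$, and there are two cases.

- If $25Q\not\subset3Q_0$, then $\ell(Q)>\frac1{12}$, and we apply (4.10) at boundedly many scales.
- Otherwise $25Q$ contains a point $y\in G$ with $V(y)\le\Lambda\mathfrak m$, and we apply Lemma 11.

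In both cases $|u_t(x)-u_1(x)|\lesssim\Lambda\mathfrak m$ for $x\in Q$ and $\ell(Q)/2\le t\le\ell(Q)$. Undo the rescaling and use $\mu(Q_0)\le C_n\ell(Q_0)^{n-1}$. We obtain
$$\Xi(Q_0)\le C\Lambda\,\nu(23Q_0)+\sum_{W\in\mathcal W}\Xi(W).$$
The tree is finite. By (4.11) and induction on the side length, $\Xi(Q_0)\le2C\Lambda\,\nu(23Q_0)$ for every $Q_0\in S\setminus\{R\}$.

Each grandchild $Q$ of $R$ satisfies $23Q\subset11R$. Using (4.10) for the first two generations, and then Lemma 9, we find
$$\Xi(R)\lesssim\Lambda\,\nu(11R)\le\Lambda\big(|f(11R)|+2D(S(R))\big).$$

For each $x$, the intervals $\mathcal I_R(x)$ of the tops $R\ni x$ tile $[2^{-J-1},2^J]$. By (4.3),
$$\int|u_{2^{-J-1}}-u_{2^J}|\,d\mu\le\sum_{R\text{ top}}\Xi(R)\lesssim\Lambda\delta^{-1}\|f\|_1.$$
As $J\to\infty$, the integrand tends to $|u|$ at every point. Fatou's lemma proves Theorem 3. ∎

## 5. Proof of Theorem 4

*A maximal inequality.* Let $M$ be the centered Hardy–Littlewood maximal operator on $\mathbb R^n$, and let $[\mu]_{n-1}\le1$. We claim that
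$$\int Mv\,d\mu\lesssim|Av|(\mathbb R^n)\tag{5.1}$$
for every compactly supported $v\in BV^A(\mathbb R^n)$.

Let $t(x)$ be a Borel function with finitely many positive values, and put
$$\tilde\mu=\int\frac{1_{B(x,t(x))}}{|B(x,t(x))|}\,d\mu(x).$$
This measure has bounded density, and
$$\tilde\mu(B(z,r))\le\mu(B(z,2r))+\int_{|x-z|\ge2r}\Big(\frac{2r}{|x-z|}\Big)^nd\mu(x)\lesssim r^{n-1}.$$
Theorem 3, applied to mollifications of $v$, gives $\int|v|\,d\tilde\mu\lesssim|Av|(\mathbb R^n)$. Taking the supremum over the functions $t(\cdot)$ proves (5.1).

Theorem 4 is local, so we may assume that $u$ has compact support in $\mathbb R^n$. Let $\Theta_u$ be the set where $|Au|$ has positive upper $(n-1)$-density.

*Points of $\Theta_u$.* This part is known [A]; we recall the argument. Let $L$ be an annihilator with $\ker L(\xi)=\operatorname{im}A(\xi)$ for $\xi\ne0$ [VS]. By the proof of Lemma 8, for every $\theta\ne0$ there is a hyperplane on which $L(\xi)\theta$ vanishes only at $\xi=0$. Under this hypothesis, [ADHR, Theorem 1.5] says that the restriction of $|Au|$ to $\Theta_u$ is concentrated on an $(n-1)$-rectifiable set.

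By the density theorem [AFP, Theorem 2.56], $\mathcal H^{n-1}|_{\Theta_u}\ll|Au|$. So countably many Lipschitz hypersurfaces cover $\Theta_u$ up to an $\mathcal H^{n-1}$-null set. By [AS, §2.3], each such hypersurface meets $S_u\setminus J_u$ in an $\mathcal H^{n-1}$-null set.

*Points outside $\Theta_u$.* It remains to prove that $\mathcal H^{n-1}(S_u\setminus\Theta_u)=0$. Suppose not. Then this Borel set contains a compact set $K$ with $0<\mathcal H^{n-1}(K)<\infty$ [F, 2.10.48]. By Frostman's lemma, $K$ supports a measure $\mu\ne0$ with $[\mu]_{n-1}\le1$. Since $|Au|$ has density zero on $K$, the density theorem gives $|Au|(K)=0$.

Let $K_r$ be the $r$-neighborhood of $K$. Choose smooth cutoffs with $1_{K_r}\le\chi_r\le1_{K_{2r}}$ and $|\nabla\chi_r|\lesssim1/r$, and put $v^r=\chi_r(u-u_r)$. By (4.1),
$$u-u_r=-\int_0^rk_t*Au\,dt.$$
It follows that
$$|Av^r|(\mathbb R^n)\lesssim|Au|(K_{3r})\longrightarrow0\qquad(r\to0).$$
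By (5.1), $Mv^r\to0$ $\mu$-almost everywhere along some sequence $r\to0$.

Near $K$ we have $u=u_r+v^r$, and $u_r$ is continuous. So for every $x\in K$,
$$\limsup_{t,t'\to0}\frac1{|B_t||B_{t'}|}\int_{B(x,t)}\int_{B(x,t')}|u(y)-u(z)|\,dy\,dz\le2Mv^r(x).$$
The left side therefore vanishes for $\mu$-almost every $x$. Every such $x$ is a Lebesgue point of $u$, which contradicts $K\subset S_u$. ∎
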